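\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title{Selection of small solitons for 2D nonlinear Schr\"odinger equations with a generic potential and any real power $p\ge3$}
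\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study small $H^1$ solutions of
$$iu_t+\Delta u=Vu\pm|u|^{p-1}u,\qquad (x,t)\in\R^2\times\R .$$
Mizumachi proved that for $p\ge3$ they split into a solitary wave and a dispersive wave, provided $-\Delta+V$ has exactly one eigenvalue and no threshold resonance. We obtain the same conclusion for every real $p\ge3$ and an open dense set of potentials, with any number of eigenvalues and with no Fermi golden rule hypothesis. Unless $p$ is an odd integer, the nonlinearity is too rough for normal forms of arbitrary order. We show that its singularities along nodal curves are themselves a source of radiation.
\end{abstract}

\section{Introduction}
This paper concerns the large time behavior of small solutions to
\begin{equation}\label{NLS}
iu_t+\Delta u=Vu+f(u)\quad\text{on }\R^2\times\R,\qquad u(0)=u_0\in H^1(\R^2).
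\end{equation}
Here $V$ is real and decays at infinity, $f(u)=\alpha|u|^{p-1}u$, $\alpha=\pm1$, and $p\ge3$ is a real number. By conservation of mass and energy, small data give global solutions with $\sup_t\|u(t)\|_{H^1}\lesssim\|u_0\|_{H^1}$.

A branch of small solitary waves bifurcates from each simple negative eigenvalue of $L=-\Delta+V$. When there is only one eigenvalue, Soffer and Weinstein \cite{SW1} showed that this branch attracts small localized solutions; see Kirr and Zarnescu \cite{KZ} for the plane. Gustafson, Nakanishi and Tsai \cite{GNT} treated the energy class in three dimensions. Mizumachi \cite{Mi} did so in two dimensions for all $p\ge3$, replacing the endpoint Strichartz estimate by a smoothing estimate of Kato type.

With several eigenvalues the linear equation has quasi-periodic solutions, and the same conclusion can hold only if the nonlinearity makes them radiate. This mechanism, the nonlinear Fermi golden rule, goes back to Sigal \cite{Si} and Buslaev and Perelman \cite{BP}. Tsai and Yau \cite{TY} and Soffer and Weinstein \cite{SW2} used it for two eigenvalues. The works closest to ours are those of Cuccagna and Maeda, who allow any number of eigenvalues in three dimensions \cite{CM1,CM2} and in one dimension \cite{CM3}. Their nonlinearities are smooth, and the golden rule is a hypothesis. In \cite{CM2} it is deduced for generic nonlinearities from another nonvanishing hypothesis. Cuccagna and Tarulli \cite{CT} studied planar solutions near a ground state, also assuming the golden rule.

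We remove the restriction to one eigenvalue from the theorem of \cite{Mi}, in its whole range of powers, for an open dense set of potentials. The main difficulty lies in the powers that are not odd integers. The first radiating harmonic may have order much larger than $p$, whereas the Taylor expansion of $f$ around a solitary wave breaks down at spatial infinity and along the nodal curves of the excited states. Moreover, infinitely many harmonics are present at leading order.

Our strategy has three parts. First we construct a Lipschitz version of the refined profile of \cite{CM2} and reduce the theorem to one inequality: the error of the profile is bounded by the radiation it emits. Next we determine the size and the limiting shapes of this error. At relative distance $\delta$ from an excited state, it contains a term of size $\delta^{p+1}$ that concentrates on the nodal set and can dominate every resonant monomial. Finally we show that all limiting shapes radiate for a generic $V$. For singular shapes this follows from the singularity, through the identity \eqref{kink}. For smooth shapes we deform $V$ analytically until the nonlinearity acts essentially at finitely many points, where no cancellation is possible.

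The principle that singularities force radiation is familiar in inverse scattering \cite{BPS}. Point nonlinearities have served as computable models for the golden rule \cite{KKS}. The use of transversality for eigenfunctions follows Uhlenbeck \cite{U}.

Section 2 contains the main result, the linear estimates, the profile and the key inequality. In Section 3 we deduce the theorem from that inequality. Section 4 proves the inequality under explicit conditions on $V$, and Section 5 shows that these conditions hold on a dense set.

We end with notation. We write $\la f,g\ra=\int fg\,dx$, $\|u\|_{H^{l,s}}=\|\la x\ra^su\|_{H^l}$ and $L^{2,s}=H^{0,s}$, and we fix $s=3/2$. For $m\in\Z^n$ put $[m]=(|m_1|,\dots,|m_n|)$ and $|m|=\sum|m_k|$. Vectors are multiplied and ordered componentwise, $r^a=\prod r_k^{a_k}$, $\be_k$ are the unit vectors, and $0\in\N$. The Dirac mass on $\R$ is $\delta_0$.

\section{The main result and preliminaries}
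Fix $\sigma>3$. Let $\cV$ be the Banach space of real continuous functions $V$ with $\la x\ra^\sigma V\to0$ at infinity, normed by $\sup\la x\ra^\sigma|V|$. Let $G_0$ be convolution with $-(2\pi)^{-1}\log|x|$. We call $V$ \emph{regular} if the Fredholm operator
\begin{equation}\label{reg}
(\psi,c)\mapsto\Bigl(\psi+G_0V\psi-c,\ \int V\psi\,dx\Bigr)
\end{equation}
is invertible on $L^{2,-s}\times\C$. This is the condition of \cite{JN,Sch,Mi} that $0$ be neither a resonance nor an eigenvalue of $L$. The map $\psi\mapsto\operatorname{sgn}(V)|V|^{1/2}\psi$ identifies the kernels in the two formulations.

When the eigenvalues of $L$ are simple, we denote them by $E_1<\dots<E_n<0$ and put $\kappa_k=\sqrt{-E_k}$. We choose real normalized eigenfunctions $\phi_k$ with $\phi_1>0$, and $P_c$ is the projection onto their orthogonal complement. For small $\rho\ge0$, let $Q_{j,\rho}=\rho\phi_j+O(\rho^p)$ be the real solution of
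$$LQ+f(Q)=\omega Q,\qquad\la Q,\phi_j\ra=\rho,$$
with $\omega$ near $E_j$. It is given by Lemma \ref{profile} below.

\begin{theorem}\label{main}
Let $p\ge3$ be real and $\alpha=\pm1$. There is an open dense set $\mathcal G\subset\cV$ of regular potentials with simple eigenvalues, containing every regular potential with at most one eigenvalue, for which the following holds. For each $V\in\mathcal G$ there is $\ep_0>0$ such that, if $\|u_0\|_{H^1}<\ep_0$, the solution of \eqref{NLS} satisfies
$$\lim_{t\to\infty}\|u(t)-e^{i\theta(t)}Q_{j,\rho_+}-e^{-itL}v_+\|_{H^1}=0$$
for some index $j$, some $\rho_+\ge0$, a real $C^1$ function $\theta$ and some $v_+\in P_cH^1$. If $L$ has no eigenvalue, the solitary wave is absent.
\end{theorem}

\begin{remark}
Every potential admitted in \cite{Mi} lies in $\mathcal G$ for a suitable $\sigma$, so Theorem \ref{main} contains the main theorem there. The set $\mathcal G$ may depend on $p$. We do not determine the dynamics for potentials in the closed nowhere dense set $\cV\setminus\mathcal G$.
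\end{remark}

We begin with the linear estimates, which are essentially those of \cite{Mi}. Let $R(\lambda)=(L-\lambda)^{-1}$ and
$$Z=L^\infty_tH^1\cap L^{5/2}_tW^{1,10}\cap L^2_tH^{1,-s}.$$

\begin{lemma}\label{lin}
The regular potentials form an open dense subset of $\cV$, on which the number of eigenvalues, with multiplicity, is finite and locally constant. If $V$ is regular, then $R(\lambda)P_c$ is bounded from $L^{2,s}$ to $H^{1,-s}$ uniformly in $\lambda\notin\R$. Moreover, solutions of $i\eta_t=L\eta+P_cg$ with $\eta(0)\in P_cH^1$ satisfy
\begin{equation}\label{Str}
\|\eta\|_Z\lesssim\|\eta(0)\|_{H^1}+\|g\|_{L^1_tH^1+L^2_tH^{1,s}},
\end{equation}
as well as the same estimate with one derivative less.
\end{lemma}

\begin{proof}
Openness is clear. Suppose $\int V\ne0$, and replace $G_0$ by $tG_0$ in \eqref{reg}. The resulting operator is invertible at $t=0$, so $tV$ is regular for $t$ outside a discrete set. This gives density.

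As $\lambda\to0$, the free resolvent equals $c(\lambda)\la\cdot,1\ra+G_0+o(1)$ as a map $L^{2,s}\to L^{2,-s}$, where $|c(\lambda)|\to\infty$. With $c=c(\lambda)\int(g-V\psi)$, the equation $(L-\lambda)\psi=g$ thus becomes a system for $(\psi,c)$ whose operator tends to \eqref{reg}. Hence $R(\lambda)$ is bounded near $0$ and there are no eigenvalues near $0$, locally uniformly in $V$. Away from $0$, the resolvent bound is the limiting absorption principle \cite{Ag}.

By Kato's theory \cite{K2}, this bound gives the homogeneous and inhomogeneous $L^2_tL^{2,-s}$ estimates. Schlag \cite{Sch} proved $\|e^{-itL}P_c\|_{L^1\to L^\infty}\lesssim|t|^{-1}$ for regular $V=O(\la x\ra^{-\sigma})$ with $\sigma>3$, which gives the non-endpoint Strichartz estimates. The mixed estimates follow from the Christ--Kiselev lemma \cite{ChK}.

To add a derivative, commute with $(L+M)^{1/2}$ for large $M$. This suffices because
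$$(L+M)^{1/2}-(M-\Delta)^{1/2}=\frac1\pi\int_0^\infty\sqrt t\,(L+M+t)^{-1}V(M+t-\Delta)^{-1}dt$$
has norm $O(M^{-1/2})$ on $L^2$, $L^{10}$ and $L^{2,\pm s}$.
\end{proof}

Put $\cE(\lambda)=(2\pi i)^{-1}(R(\lambda+i0)-R(\lambda-i0))$ for $\lambda>0$, and $\cE(\lambda)=0$ for $\lambda\le0$. As a map $H^{-1,s}\to L^{2,-s}$ it is bounded uniformly in $\lambda$, by duality, and continuous in $(\lambda,V)$ for $\lambda>0$. We say that $S\in H^{-1,s}$ \emph{radiates at} $\lambda$ if $\cE(\lambda)S\ne0$.

Next we construct the profile. Call $V_0$ \emph{nonresonant} if it is regular and has $n\ge1$ eigenvalues, all simple and linearly independent over $\mathbb Q$. Let
$$\Z^n_1=\Bigl\{m\in\Z^n:\sum m_k=1\Bigr\},\qquad\lambda_m=m\cdot E.$$
Choose an integer $N_0\ge1$ with $N_0|E_k-E_l|>|E_1|$ for $k\ne l$. Put $K=2n(N_0+1)$ and
$$\cN=\{m\in\Z_1^n:|m|\le K,\ \lambda_m<0\}.$$
If $m\in\Z_1^n$ and $|m|>K$, there are $k>l$ with $|m_k|,|m_l|>N_0$, and $\tilde m=(N_0+1)\be_k-N_0\be_l$ has $\lambda_{\tilde m}>0$. Therefore
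\begin{equation}\label{dom}
m\in\Z_1^n\setminus\cN\ \Longrightarrow\ [\tilde m]\le[m]\text{ for some $\tilde m\in\Z_1^n$ with }|\tilde m|\le K,\ \lambda_{\tilde m}>0 .
\end{equation}

We keep $K$ and $\cN$ for all $V$ near $V_0$. For $m\in\cN$ let $R_m=R(\lambda_m)$, understood as the reduced resolvent if $m=\be_k$. For a small $\gamma>0$ put $X^l=e^{-\gamma\la x\ra}H^l$. Then $R_m:X^0\to X^2$ is bounded uniformly in $V$ near $V_0$.

For $z_k=\rho_ke^{i\theta_k}$ and real functions $\Psi_m$, write
$$\Phi=z\cdot\phi+\sum_{m\in\cN}e^{im\cdot\theta}\Psi_m,\qquad f(\Phi)=\sum_{m\in\Z^n_1}e^{im\cdot\theta}F_m,\qquad\cR=\sum_{m\notin\cN}e^{im\cdot\theta}F_m .$$
The Fourier coefficients $F_m$ are real. We impose
\begin{equation}\label{sys}
(\omega_k-E_k)\rho_k=\la F_{\be_k},\phi_k\ra,\qquad\Psi_m=R_m\bigl(m\cdot(\omega-E)\Psi_m-F_m\bigr)\quad(m\in\cN),
\end{equation}
with $\omega_k=E_k$ if $\rho_k=0$. Let $\cB$ be the convex set of $(\rho,\Psi)$ such that $|\rho|\le\ep$ and $\|\Psi_m\|_{X^2}\le\rho_k$ whenever $m_k\ne0$.

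\begin{lemma}\label{profile}
Let $\ep$ be small and $\mu=\ep^{p-1}$. For $|\rho|\le\ep$, the system \eqref{sys} has a unique solution in $\cB$, obtained by contraction, and $|\omega-E|\lesssim\mu$. The maps
$$z\mapsto\Phi(z)-z\cdot\phi\in X^2,\qquad z\mapsto\cR(z)\in X^0,\qquad z\mapsto(\omega-E)z$$
have Lipschitz constants $O(\mu)$, and
\begin{equation}\label{approx}
i\frac d{dt}\Phi(e^{-i\omega t}z)\Big|_{t=0}=L\Phi+f(\Phi)-\cR .
\end{equation}
On the coordinate axes, $\cR=0$ and $\Phi(\rho e^{i\theta}\be_j)=e^{i\theta}Q_{j,\rho}$.
\end{lemma}

\begin{proof}
On $\cB$ we have $\|\Phi\|_{X^2}\lesssim\ep$ and $\|\pd_{\theta_k}\Phi\|_{X^2}\lesssim\rho_k$. So $F_m$ is $O(\mu)$-Lipschitz in $(\rho,\Psi)$, and $\|F_m\|_{X^0}\lesssim\mu\rho_k$ if $m_k\ne0$.

Eliminate $\omega$ by the first equation. For $m_k\ne0$, the product $\la F_{\be_k},\phi_k\ra\Psi_m/\rho_k$ is also $O(\mu\rho_k)$ and $O(\mu)$-Lipschitz on $\cB$. Thus the second equation defines a contraction. Its fixed point is $O(\mu)$-Lipschitz in $\rho$, and $\|\Psi_m\|_{X^2}\lesssim\mu\rho_k$ for $m_k\ne0$. The Lipschitz bounds in $z$ follow from $\rho_k|e^{i\theta_k}-e^{i\tilde\theta_k}|\le2|z_k-\tilde z_k|$.

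Finally, \eqref{sys} is \eqref{approx} written harmonic by harmonic, and on the $j$th axis only the harmonic $\be_j$ occurs.
\end{proof}

We measure the error in the weak norm of $\mathcal Y=H^{-1,s}\cap W^{-1,10}$:
$$\cD(z)=\sup_\theta\bigl(\|\cR(\rho e^{i\theta})\|_{\mathcal Y}+\|\nabla_\theta\cR(\rho e^{i\theta})\|_{\mathcal Y}\bigr).$$
This is a continuous function of $\rho$, and $\cD\lesssim|\rho|^p$. The key inequality is the following. It is proved in Sections 4 and 5.

\begin{proposition}\label{key}
Every nonempty open set of regular potentials with $n\ge2$ eigenvalues contains a nonresonant $V_0$ with the following property. There are a neighborhood $\cU$ of $V_0$, constants $C_0,\ep_1>0$ and a finite set $\cM\subset\{m:\lambda_m>0\}$ such that
\begin{equation}\label{FGR}
\cD(z)<C_0\sum_{m\in\cM}\|\cE(\lambda_m)F_m\|_{L^{2,-s}}
\end{equation}
whenever $V\in\cU$, $|z|\le\ep_1$, and $z$ has at least two nonzero entries.
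\end{proposition}

In particular, $\cD$ vanishes only on the axes.

\section{Proof of Theorem \ref{main}}
By Lemma \ref{lin}, it suffices to treat the regular potentials with $n\le1$, and a neighborhood of each $V_0$ given by Proposition \ref{key}. In the first case $\cD\equiv0$, with $\Phi=0$ if $n=0$.

Let $\ep$ be a large fixed multiple of $\|u_0\|_{H^1}$ and $\mu=\ep^{p-1}$. By Lemma \ref{profile} we can decompose
$$u=\Phi(z)+\eta,\qquad\eta=P_c\eta,\qquad|z|+\|\eta\|_{H^1}\le\ep,$$
with $z$ Lipschitz in $t$. Put $Y=\dot z+i\omega(z)z$. From \eqref{approx} and the Lipschitz bounds, for almost every $t$,
\begin{equation}\label{eta}
i\eta_t=L\eta+\cR+g-iY\cdot\phi+O_{X^2}(\mu|Y|),\qquad g=f(\Phi+\eta)-f(\Phi).
\end{equation}
Pairing with $\phi_k$ gives
\begin{equation}\label{Y}
|Y|\lesssim\cD+\mu\|\eta\|_{H^{1,-s}}.
\end{equation}
On a time interval $[0,T]$ set
$$\bM_1=\|\eta\|_Z,\qquad\bM_2=\|\cD(z(t))\|_{L^2}.$$
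These are finite and continuous in $T$ by the local theory.

First we estimate $\bM_1$. H\"older's inequality gives
$$\|f(\eta)\|_{H^1}\lesssim\|\eta\|_{W^{1,10}}^{5/2}\|\eta\|_{L^{4p-10}}^{p-5/2},$$
and $4p-10\ge2$. The function $\tilde g=g-f(\eta)$ satisfies
$$|\tilde g|+|\nabla\tilde g|\lesssim(|\Phi|+|\eta|)^{p-2}\bigl(|\Phi||\eta|+|\Phi||\nabla\eta|+|\nabla\Phi||\eta|\bigr),$$
so $\|\tilde g\|_{H^{1,s}}\lesssim\mu\|\eta\|_{H^{1,-s}}+\ep\|\eta\|_{W^{1,10}}^{5/4}\|\eta\|_{H^1}^{p-9/4}$. Hence
\begin{equation}\label{g}
\|g\|_{L^1_tH^1+L^2_tH^{1,s}}\lesssim\mu\bM_1+\bM_1^p .
\end{equation}

The term $\cR$ is controlled only in $\mathcal Y$, so we smooth it. The operator $\mathcal K=(L+M)^{-1}P_c$ maps $\mathcal Y$ to $H^{1,s}\cap W^{1,10}$, and $\tilde\eta=\eta+\mathcal K\cR$ solves
\begin{equation}\label{teta}
i\tilde\eta_t=L\tilde\eta+\mathcal K(M\cR+i\pd_t\cR)+P_c\bigl(g+O_{X^2}(\mu|Y|)\bigr).
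\end{equation}
We have $\|\pd_t\cR\|_{\mathcal Y}\lesssim\cD+\mu|Y|$ and $\|\mathcal K\cR\|_Z\lesssim\bM_2+\ep$. Thus \eqref{Str}, \eqref{Y} and \eqref{g} yield
\begin{equation}\label{M1}
\bM_1\lesssim\ep+\bM_2+\mu\bM_1+\bM_1^p .
\end{equation}

Next we estimate $\bM_2$ when $n\ge2$. Since $\|\eta\|_{L^2}\le\ep$ at $t=0$ and $t=T$, Duhamel's formula for \eqref{eta} gives
$$\Bigl\|\int_0^Te^{itL}P_c\cR\,dt\Bigr\|_{L^2}\lesssim\bM_3:=\ep+\mu(\bM_1+\bM_2)+\bM_1^p .$$
Let $\cR_T=1_{[0,T]}\cR(z(t))$ and $\hat\cR_T(\lambda)=\int e^{it\lambda}\cR_T\,dt$. Apply the homogeneous smoothing estimate to the integral above. By the spectral theorem and Plancherel's theorem,
$$\|\cE(\lambda)\hat\cR_T(\lambda)\|_{L^2_\lambda L^{2,-s}}\lesssim\bM_3.$$
For $m\in\cM$ and $\tau>1$ define
$$\mathcal I_m(t)=\frac1\tau\int_0^\tau e^{i\lambda_mt'}\cR_T(t+t')\,dt'.$$
This average multiplies $\hat\cR_T$ by a function of modulus at most $\min(1,2/(\tau|\lambda-\lambda_m|))$. Since $\cE$ is bounded, and continuous at $\lambda_m$,
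\begin{equation}\label{avg}
\|\cE(\lambda_m)\mathcal I_m\|_{L^2_tL^{2,-s}}\le C\bM_3+o_{\tau\to\infty}(1)\,\bM_2 .
\end{equation}

Let $0\le t\le T-\tau$ and $z(t)=\rho e^{i\theta}$. By Gronwall's inequality and Lemma \ref{profile}, for $0\le t'\le\tau$,
$$\|\cR(z(t+t'))-\cR(\rho e^{i(\theta-Et')})\|_{\mathcal Y}\le C_\tau\mu\Bigl(\cD(z(t))+\int_t^{t+\tau}|Y|\Bigr).$$
The function $\theta\mapsto\cR(\rho e^{i\theta})$ differs from its Fej\'er mean of order $J$ by $o_{J\to\infty}(1)\cD$. If the frequencies $\lambda_{\tilde m}$ occurring in this mean are distinct, it follows that
$$\|\mathcal I_m(t)-e^{im\cdot\theta}F_m\|_{\mathcal Y}\le\Bigl(o_{J\to\infty}(1)+\frac{C_J}\tau+C_\tau\mu\Bigr)\cD(z(t))+C_\tau\mu\int_t^{t+\tau}|Y|.$$

We choose the parameters in the following order. Take $J$ large in terms of $C_0$, $\cM$ and the norms of the $\cE(\lambda_m)$ near $V_0$. Shrink $\cU$ so that the above frequencies are distinct, and fix $V\in\cU$. Then take $\tau$ large, and finally $\ep$ small. Now \eqref{FGR} gives
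$$\cD(z(t))\le2C_0\sum_{m\in\cM}\|\cE(\lambda_m)\mathcal I_m(t)\|_{L^{2,-s}}+C_\tau\mu\int_t^{t+\tau}|Y|.$$
For $t>T-\tau$ we use $\cD\lesssim\ep^p$. With \eqref{Y} and \eqref{avg} we get $\bM_2\lesssim\bM_3$. Together with \eqref{M1} and continuity in $T$, this proves
$$\bM_1+\bM_2\lesssim\ep\qquad\text{for }T=\infty .$$

The function $\cD(z(t))$ is square integrable and uniformly continuous, so it tends to $0$. Hence $z(t)$ approaches the axes, and $\mathcal K\cR\to0$ in $H^1$. By \eqref{teta} and \eqref{Str}, there is $v_+\in P_cH^1$ with $\eta(t)-e^{-itL}v_+\to0$ in $H^1$.

Since $e^{-itL}v_+\rightharpoonup0$ and $\Phi(z(t))$ stays in a compact set, conservation of mass shows that $\|\Phi(z(t))\|_{L^2}$ converges. By Lemma \ref{profile}, $\|Q_{j,\rho}\|_{L^2}$ is strictly increasing in $\rho$. So the limit set of $\rho(t)$ is finite. Being connected, it is a single point $\rho_+\be_j$. If $\rho_+>0$, we take for $\theta$ a $C^1$ function with $\theta-\arg z_j\to0$; otherwise $\theta=0$. This proves Theorem \ref{main}.\qed

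\section{Lower bounds for the radiation}
Let $V_0$ be nonresonant with $n\ge2$. In this section we give conditions on $V_0$ that imply \eqref{FGR}: condition (G0) when $p$ is an odd integer, and conditions (G1)--(G4) otherwise.

Suppose that no choice of $\cU,C_0,\ep_1,\cM$ works. Then there are sequences $V\to V_0$ and $\rho\to0$, with $\rho$ off the axes, along which $\|\cE(\lambda_m)F_m\|_{L^{2,-s}}\le o(1)\cD$ for every $m$ with $\lambda_m(V_0)>0$. We suppress the index of the sequence and pass to subsequences freely. It suffices to find such an $m$ and numbers $D>0$ with
\begin{equation}\label{goal}
\cD\lesssim D,\qquad F_m/D\to S\text{ in distributions},\qquad S\text{ radiates at $\lambda_m$ for }V_0 .
\end{equation}
Indeed $\|F_m\|_{\mathcal Y}\le\cD$, so the convergence is weak in $H^{-1,s}$, and the continuity of $\cE$ gives a contradiction.

Write $\rho=\ep r$ with $\max_kr_k=r_j=1$, and put $\mu=\ep^{p-1}$. From now on we divide $\Phi$ and $\Psi_m$ by $\ep$, and $F_m$, $\cR$ and $\cD$ by $\ep^p$. The system \eqref{sys} becomes
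\begin{equation}\label{sys2}
(\omega_k-E_k)r_k=\mu\la F_{\be_k},\phi_k\ra,\qquad\Psi_m=R_m\bigl(m\cdot(\omega-E)\Psi_m-\mu F_m\bigr).
\end{equation}

First let $p$ be an odd integer. Then only finitely many $F_m$ are nonzero. In the unknowns $\Psi_m/r^{[m]}$, the system \eqref{sys2} is polynomial, with parameters $\mu$ and $r_k^2$. Its solution is therefore a convergent power series in $\mu$, and
$$F_m=r^{[m]}\sum_{N\ge0}\mu^NF_{m,N}(r),$$
where $F_{m,N}$ is a polynomial in the $r_k^2$. By scaling, $r^{[m]}F_{m,N}$ is homogeneous of degree $p+N(p-1)$. Let $N(m)$ be the least $N\ge0$ with $p+N(p-1)\ge|m|$. Then
$$F_m=\mu^{N(m)}r^{[m]}\Bigl(\sum_cr^{2c}S_{m,c}+O_{X^2}(\mu)\Bigr),$$
where $c\in\N^n$ runs over $2|c|=p+N(m)(p-1)-|m|$.

Let $\cM_0$ consist of the $m\in\Z_1^n\setminus\cN$ for which $[m]$ is minimal. By \eqref{dom}, this set is finite and $\lambda_m>0$ on it. We require:
\begin{itemize}
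\item[(G0)] For each $m\in\cM_0$, the functions $\cE(\lambda_m)S_{m,c}$ are linearly independent.
\end{itemize}
Since $\mu^{N(m)}r^{[m]}$ decreases as $[m]$ increases, (G0) gives \eqref{goal} with $D=\max_{m\in\cM_0}\mu^{N(m)}r^{[m]}$.

\emph{In the rest of this section, $p$ is not an odd integer.} We need the behavior of bound states at infinity.

\begin{lemma}\label{far}
Let $(-\Delta+W+\kappa^2)Q=0$, where $|W|\le C\la x\ra^{-3}$, $\|Q\|_{L^2}\le C$ and $C^{-1}\le\kappa\le C$. Then $|Q|+|\nabla Q|\lesssim\la x\ra^{-1/2}e^{-\kappa|x|}$. As $t\to\infty$,
$$\sqrt t\,e^{\kappa t}Q(t\xi)\to A(\xi):=-(8\pi\kappa)^{-1/2}\int e^{\kappa\xi\cdot y}WQ\,dy\quad\text{in }C^1(S^1).$$
The bound and the convergence are uniform for fixed $C$.
\end{lemma}

\begin{proof}
For large $|x|$, the function $(|x|^{-1/2}-|x|^{-1})e^{-\kappa|x|}$ is a supersolution. The maximum principle and interior estimates give the bound.

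Write $Q=-(2\pi)^{-1}K_0(\kappa|\cdot|)*(WQ)$, and note that the angular derivative of $|x-y|$ in $x$ is at most $|y|$. Multiply this integral and its angular derivative by $|x|^{1/2}e^{\kappa|x|}$. The region $|x-y|\le|x|/2$ contributes $O(|x|^{-1/2})$. Elsewhere the integrands are $O(\la y\ra^{-5/2})$, and they converge locally uniformly in $y$ by the asymptotics of $K_0$ and $K_0'$.
\end{proof}

Let $A_k$ be the function $A$ associated with $\phi_k$. For $y\in\R^n$ let $f_m(y)$ be the $m$th Fourier coefficient of $\theta\mapsto f(\sum_ky_ke^{i\theta_k})$. It is real, $C^2$ and homogeneous of degree $p$.

Given $j$, a prime denotes deletion of the $j$th entry. For $|m'|>p+2$, Taylor expansion in $y'$ shows that $f_m$ and its first two derivatives in $y'$ are $O(\la y_j\ra^{-2})$, locally uniformly in $y'$. So
$$g_m(y')=\int_\R f_m(y)\,dy_j$$
is $C^2$ and homogeneous of degree $p+1$.

For $k\ne j$ put $b_k=|E_k-E_j|/|E_j|$, computed at $V_0$. Call $a=(a_k)_{k\ne j}\in\N^{n-1}$ \emph{high} if $a\cdot b>1$ and \emph{low} if $a\cdot b<1$. Equality is excluded by nonresonance. Call $m\in\Z_1^n$ high or low according to $[m']$. At $V_0$ we have
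\begin{equation}\label{low}
-\lambda_m\ge\kappa_j^2(1-[m']\cdot b).
\end{equation}
By \eqref{dom}, every low $m$ therefore belongs to $\cN$.

Let $\cA_j$ be the finite set of minimal high $a$, where for $j\ge2$ we keep only those with $|a|\le p+1$. For $a\in\cA_j$ define $m(a)\in\Z_1^n$ by $m(a)_k=a_k\operatorname{sgn}(E_k-E_j)$ for $k\ne j$. Then $\lambda_{m(a)}>0$. Put
$$S_a=h_a(\phi_j)\prod_{k\ne j}\phi_k^{a_k},\qquad h_a(y)=\begin{cases}\delta_0(y)&\text{if $j\ge2$ and }|a|=p+1,\\|y|^{p-1}y^{1-|a|}&\text{otherwise.}\end{cases}$$
We require the following of $V_0$.
\begin{itemize}
\item[(G1)] Zero is a regular value of every $\phi_j$ and every $A_j$.
\item[(G2)] For every $j$ and $a\in\cA_j$, the source $S_a$ radiates at $\lambda_{m(a)}$.
\item[(G3)] Let $j\ge2$, and let $r'\ne0$ be supported in $\{k:pb_k<1\}$. Then $\delta_0(\phi_j)g_m(r'\phi')$ radiates at $\lambda_m$ for some $m$ with $\lambda_m>0$ and $|m'|>(p+2)K$.
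\item[(G4)] If $r$ has at least two nonzero entries, then $f_m(r\phi)$ radiates at $\lambda_m$ for some $m$ with $\lambda_m>0$.
\end{itemize}

The delicate case is $\delta:=|r'|\to0$. For $a\in\cA_j$, put $\ell_a=\log(1/\delta)$ if $h_a=\delta_0$, and $\ell_a=1$ otherwise. Define
$$D=D_0+\sum_{a\in\cA_j}\ell_ar^a,\qquad D_0=\begin{cases}0&\text{if }j=1,\\\delta^{p+1}&\text{if }j\ge2.\end{cases}$$
Let $N_k$ be the least integer with $N_kb_k>1$. We have $r^a\le D$ for every high $a$. In particular $r_k^{N_k}\le D$, and so $\delta^C\lesssim D\lesssim\delta$.

\begin{lemma}\label{axis}
Assume (G1) and $\delta\to0$. Then $\cD\lesssim D$, and the following limits hold in the sense of distributions.
\begin{itemize}
\item[(a)] If $D_0=o(D)$, $a\in\cA_j$ and $\ell_ar^a\gtrsim D$, then $F_{m(a)}/(\ell_ar^a)$ tends to a nonzero multiple of $S_a$.
\item[(b)] If $j\ge2$, $r'/\delta\to\hat r$ and $|m'|>(p+2)K$, then $F_m/\delta^{p+1}\to\delta_0(\phi_j)g_m(\hat r\phi')$.
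\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the nodal set.} Let $Q=Q_{j,\ep}/\ep$, and let $-\kappa^2$ be its frequency. Put $\Omega=e^{-\kappa\la x\ra}$ and $q=Q/\Omega$. Since $\kappa\to\kappa_j$ and $Q\to\phi_j$ in $C^1_{loc}$, Lemma \ref{far} and (G1) give
\begin{equation}\label{q}
|q|+|\nabla q|+|\Delta q|\lesssim1,\qquad|q|+|\nabla q|\gtrsim\la x\ra^{-3/2}.
\end{equation}
For $j=1$ they also give $q\gtrsim\la x\ra^{-1/2}$, because $A_1\ge0$ and hence $A_1>0$.

With $B_x$ the unit disc centered at $x$, set
$$\|F\|_x=\sup\Bigl\{\int|F\varphi|:\varphi\in C_0^\infty(B_x),\ \|\nabla\varphi\|_{L^1}\le1\Bigr\}\lesssim\|F\|_{L^\infty(B_x)}.$$
Suppose that $\|F\|_x\le e^{-c|x|}$ for all $x$. Then
\begin{equation}\label{loc}
\|F\|_{\mathcal Y}\lesssim1\ \text{ if }c>0,\qquad|R_mF|\lesssim e^{-c|x|}\ \text{ if }0\le c<\sqrt{-\lambda_m}.
\end{equation}
The first bound follows from a partition of unity. The second holds for the free resolvent, whose kernel is locally in $W^{1,1}$ and decays at the rate $\sqrt{-\lambda_m}$. It passes to $R_m$ by the resolvent identity, since $R_m$ is bounded on $e^{-c|x|}L^\infty$.

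If $q_t$ is the truncation of $q$ at the levels $\pm t$, then
$$\int_{|q|\le t}|\nabla q|^2|\varphi|=-\int q_t\operatorname{div}(|\varphi|\nabla q)\lesssim t\|\varphi\|_{W^{1,1}}.$$
By \eqref{q} and dyadic summation, for $0<t\le1/2$,
\begin{equation}\label{sub}
\|1_{|q|\le t}\|_x\lesssim\la x\ra^3t,\qquad\bigl\|1_{|q|>t}|q|^{p-l}\bigr\|_x\lesssim\la x\ra^3\begin{cases}1&\text{if }l<p+1,\\\log(1/t)&\text{if }l=p+1,\\t^{p+1-l}&\text{if }l>p+1.\end{cases}
\end{equation}

\emph{Step 2: weights.} For $k\ne j$ put $\zeta_k=r_k\Omega^{-b_k}$ if $b_k<1$, and $\zeta_k=0$ if $b_k>1$. For low $m$ put
$$w_m=\Omega\zeta^{[m']}\quad(m\ne\be_j),\qquad w_{\be_j}=\Omega\sum_k\zeta_k .$$
By \eqref{low}, each $w_m$ is a sum of decreasing exponentials with rates strictly less than $\sqrt{-\lambda_m}$. Also $r_k|\phi_k|\lesssim w_{\be_k}$ if $b_k<1$. Let $\tau=C_1(\delta+\sum\zeta_k)$ with $C_1$ a large constant. All these weights vary by bounded factors on unit discs.

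Call $\{\Omega\ge D^{2/5}\}$ the inner region. There $\la x\ra\lesssim\log(1/\delta)$. A minimal high $a$ with $\zeta^a\ne0$ has $a\cdot b<2$, so $\zeta^a\le r^a\Omega^{-2}\le D\Omega^{-2}$. Taking $a=N_k\be_k$, we see that $\tau\lesssim\delta^c$ in the inner region for some $c>0$. In that region we also have
\begin{equation}\label{zeta}
\begin{gathered}
\ell_a\zeta^a\le D\Omega^{-2}\quad(a\in\cA_j),\qquad\tau^{p+1}\lesssim D\Omega^{-2}\quad(j\ge2),\\
\zeta^a\lesssim\delta^cD\Omega^{-2}\quad(a\text{ high},\ a\notin\cA_j).
\end{gathered}
\end{equation}
For the second bound, use $\zeta_k^{p+1}\le\zeta_k^{N_k}$ if $N_k\le p+1$, and $(p+1)b_k<2$ otherwise. For the third, either $a$ is not minimal, or $j\ge2$ and $|a|>p+1$.

\emph{Step 3: an invariant set.} By gauge invariance take $\theta_j=0$, and write
$$\Phi=Q+v,\qquad v=\sum_{k\ne j}r_ke^{i\theta_k}\phi_k+\sum_{m\in\cN}e^{im'\cdot\theta'}\psi_m .$$
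We claim that $\|\psi_m\|_{X^2}\le\sqrt\mu\,\delta$ and
\begin{equation}\label{inv}
|\psi_m|\le\sqrt\mu\,(w_m+\delta^{-1/2}D)\quad(m\text{ low}),\qquad|\psi_m|\le\sqrt\mu\,D\quad(m\text{ high}).
\end{equation}
These conditions define a closed subset of (the rescaled) $\cB$ containing $\psi=0$. So it suffices to show that the contraction \eqref{sys2} preserves them. For the $X^2$ bound this follows from the Lipschitz estimate in the proof of Lemma \ref{profile}.

Assume the conditions and split $v=v^\flat+v^\sharp$. Here $v^\flat$ consists of the terms $r_ke^{i\theta_k}\phi_k$ with $b_k<1$, and of the low harmonics $\psi_m$ truncated at the levels $\pm\sqrt\mu\,w_m$. Thus $v^\flat$ has only low harmonics, of size $O(w_m)$. We fix $C_1$ so that $|v^\flat|\le\tau\Omega/2$. The low harmonics of $v^\sharp$ are $O(\delta^{-1/2}D)$ and its high harmonics are $O(D)$. Both $v^\flat$ and $v^\sharp$ are $O(\delta e^{-\gamma|x|})$.

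All the following estimates remain valid after one differentiation in $\theta$. Since $f\in C^2$,
\begin{equation}\label{sharp}
f(Q+v)=f(Q+v^\flat)+\alpha|Q|^{p-1}\Bigl(\frac{p+1}2v^\sharp+\frac{p-1}2\overline{v^\sharp}\Bigr)+O(\delta^{1/2}De^{-\gamma|x|}).
\end{equation}
The middle term couples only $m'$ and $-m'$, so it does not mix low and high harmonics.

Outside the inner region, the monotonicity of the $w_m$ gives $|Q|+|v^\flat|\lesssim\min(D^{2/5},e^{-\gamma|x|})$. Since $p\ge3$, we get $f(Q+v^\flat)=O(D^{11/10}e^{-\gamma|x|/4})$ there.

Let $U$ be the part of the inner region where $|q|>\tau$. If $j=1$, this is the whole inner region. On the remaining part, $f(Q+v^\flat)=O(\Omega^p\tau^p)$. On $U$,
\begin{gather*}
f(Q+v^\flat)=f(Q)+P+O(\Omega^p|q|^{p-l_0}\tau^{l_0}),\\
P=\alpha\sum_{1\le l_1+l_2<l_0}\binom{\frac{p+1}2}{l_1}\binom{\frac{p-1}2}{l_2}|Q|^{p-1}Q^{1-l_1-l_2}(v^\flat)^{l_1}(\overline{v^\flat})^{l_2}.
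\end{gather*}
For $j\ge2$ take $l_0=\lfloor p\rfloor+2$. For $j=1$ take $l_0$ so large that $\tau^{l_0}\le\delta D$ on $U$. Off $U$, the function $f(Q)$ obeys the same bounds as $f(Q+v^\flat)$. Hence \eqref{sub} and \eqref{zeta} give
\begin{equation}\label{rem}
\|f(Q+v^\flat)-f(Q)-1_UP\|_x\lesssim De^{-c|x|}.
\end{equation}
For bounded $x$ we have $\tau\sim\delta$, and the left side is $O(D_0)+o(D)$.

The $m$th harmonic of $P$ is a finite sum of terms bounded by a constant times
\begin{equation}\label{terms}
\Omega^p|q|^{p-l}\zeta^a,\qquad a\ge[m'],\quad1\le l\le|a|,\quad l<l_0 .
\end{equation}
Here $\|1_U|q|^{p-l}\|_x\lesssim\la x\ra^C$, with an extra factor $\log(1/\delta)$ only when $j\ge2$ and $l=p+1$. If $m$ is high, each term contributes $O(\la x\ra^C\Omega^{p-2}D)$, by \eqref{zeta}. If $m$ is low, a term without the logarithm contributes $O(w_m)$. A term with the logarithm has $\zeta^a\le\tau^{p+1}$ and contributes $O(\delta^{-1/2}D)$. With \eqref{sharp} and \eqref{rem} we obtain
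\begin{gather}
\|F_m-1_{m=\be_j}f(Q)\|_x\lesssim w_m(x)+\delta^{-1/2}D\quad(m\text{ low}),\label{Flow}\\
\Bigl\|\sum_{m\text{ high}}e^{im\cdot\theta}F_m\Bigr\|_x+\Bigl\|\nabla_\theta\sum_{m\text{ high}}e^{im\cdot\theta}F_m\Bigr\|_x\lesssim De^{-c|x|}.\label{Fhigh}
\end{gather}

Insert these bounds in \eqref{sys2}, using \eqref{loc} and $|\omega-E|\lesssim\mu$. For $m=\be_j$ we subtract the equation of $Q$. This produces the additional source $(\omega_j+\kappa^2)(Q-\phi_j)$, which is
$$O\bigl(\mu\delta(|Q|+|\phi_j|)\bigr)=O\bigl(\mu(w_{\be_j}+D)\bigr).$$
We recover \eqref{inv} with $C\mu$ in place of $\sqrt\mu$, which proves the claim.

The error $\cR$ is the sum in \eqref{Fhigh} with finitely many harmonics removed. Hence $\cD\lesssim D$ by \eqref{loc}.

\emph{Step 4: the limits.} We work on a bounded set. In case (a), the remainders in \eqref{sharp} and \eqref{rem} are $o(D)$. In the harmonic $m(a)$, the same is true of the terms \eqref{terms} whose exponent exceeds $a$, and of all terms containing some $\psi_m$, which carry a factor $\sqrt\mu$. Up to $o(D)$, what remains is
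$$c_a1_U|Q|^{p-1}Q^{1-|a|}r^a\prod_{k\ne j}\phi_k^{a_k}.$$
If $a=\be_k$ with $b_k>1$, this comes from the middle term of \eqref{sharp}; otherwise it comes from $P$. Up to the sign $\alpha$ and a positive integer factor, $c_a$ is the product of the two binomial coefficients with $l_1=\sum_{k>j}a_k$ and $l_2=\sum_{k<j}a_k$. It is nonzero because $(p\pm1)/2\notin\N$.

Near the nodal set we use $Q$ as a coordinate. For $h_a\ne\delta_0$, assertion (a) follows by dominated convergence. For $h_a=\delta_0$, the power $p$ is even, and (a) follows from $1_U|Q|^{-1}/\log(1/\delta)\to2\delta_0(\phi_j)$.

For (b), let $J(y,w)$ be the $m'$th Fourier coefficient of $f(y+w(\theta'))$. Then $F_m=\delta^pJ(Q/\delta,v/\delta)$. If $w$ has degree at most $K$, the Taylor terms of order at most $p+2$ in $w$ do not contribute to $J$. So $J=O(\la y\ra^{-2})$ for bounded $w$. Since $v/\delta\to\sum_{k\ne j}\hat r_ke^{i\theta_k}\phi_k$ uniformly, (b) follows by dominated convergence in the coordinate $Q/\delta$.
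\end{proof}

We can now verify \eqref{goal}. If $r$ converges to a vector with at least two nonzero entries, then $\cD\lesssim1$ and $F_m\to f_m(r\phi)$, so (G4) applies. Otherwise $\delta\to0$. If $D_0=o(D)$, we use Lemma \ref{axis}(a) and (G2).

In the remaining case, $j\ge2$ and $D\sim\delta^{p+1}$. If $\hat r_k\ne0$, then $r_k^{N_k}\le D$ forces $N_k\ge p+1$, and hence $pb_k<1$. So Lemma \ref{axis}(b) and (G3) apply. Thus (G1)--(G4) imply \eqref{FGR}.

\section{Generic potentials}
Let $\cO$ be a nonempty open set of regular potentials with $n\ge2$ eigenvalues. To finish the proof of Proposition \ref{key}, we must find a nonresonant $V_0\in\cO$ satisfying (G0), or (G1)--(G4). We may shrink $\cO$ freely.

A multiple eigenvalue is split by any perturbation $W$ with $\int W\phi\tilde\phi\ne0$ for two real orthonormal eigenfunctions $\phi,\tilde\phi$ belonging to it. So we may assume that all eigenvalues are simple on $\cO$. A dot denotes the derivative with respect to $V$ in a direction $W\in C_0^\infty$. Thus
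$$\dot E_k=\int W\phi_k^2,\qquad\dot\phi_k=-R_{\be_k}(W\phi_k).$$

We call a property \emph{generic} if it holds on a residual subset of $\cO\cap\cS(\R^2)$ in the Schwartz topology. Let $\Gamma(V,y)\in\R^d$ and $\pd_y\Gamma$ be continuous, with $y$ in a manifold of dimension $d'\le d$. We use two standard forms of the parametric Sard theorem.
\begin{itemize}
\item[(T1)] Suppose that $\Gamma$ is $C^1$ along finite dimensional families in $C_0^\infty$, and that $W\mapsto\dot\Gamma$ is onto at each zero with $V\in C_0^\infty$. Then generically $0$ is a regular value of $\Gamma(V,\cdot)$. In particular there is no zero if $d'<d$.
\item[(T2)] Suppose that $d'<d$ and that $\dot\Gamma$ is continuous in $(V,y)$ for each $W$. Then generically $\Gamma(V,\cdot)$ has no zero at which $W\mapsto\dot\Gamma$ is onto.
\end{itemize}
Both follow by localizing $y$ to countably many compact sets and applying Sard's theorem along finitely many directions $W$.

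\begin{lemma}\label{eig}
The following properties are generic.
\begin{itemize}
\item[(a)] The $E_k$ are linearly independent over $\mathbb Q$, and so are the $\kappa_k$.
\item[(b)] Condition (G1) holds.
\item[(c)] Every nonzero real combination of the $\phi_k$ has only finitely many critical zeros.
\item[(d)] Two linearly independent real combinations never vanish on a common arc.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V\in C_0^\infty$, and let $x_i$ be finitely many distinct points. We first show that the derivative of $(E_k,\phi_k(x_i),\nabla\phi_k(x_i))_{k,i}$ is onto. A linear relation among the components gives
$$\sum_k\phi_k\psi_k=0,\qquad\psi_k=c_k\phi_k+R_{\be_k}\nu_k\in L^1_{loc},$$
where $\nu_k$ is a distribution of order at most one supported at the $x_i$. We have $(L-E_k)\psi_k=\nu_k-\beta_k\phi_k$ with $\beta_k=\la\nu_k,\phi_k\ra$.

Outside a disc, $\psi_k-\beta_k(2\kappa_k^2)^{-1}x\cdot\nabla\phi_k$ is a decaying solution of $(-\Delta+\kappa_k^2)\psi=0$. Such a solution has a real analytic far field $\tilde A_k$, in the sense of Lemma \ref{far}, and it vanishes near infinity if $\tilde A_k\equiv0$. Likewise $A_k$ is analytic and not identically zero.

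The terms $\phi_k\psi_k$ with $k<n$ are $O(e^{-2\kappa_{n-1}|x|})$. Comparing orders at infinity, we get first $\beta_nA_n^2=0$ and then $A_n\tilde A_n=0$. Hence $\beta_n=0$ and $\tilde A_n=0$. By unique continuation $\psi_n=0$, so $\nu_n=0$ and $c_n=0$. Downward induction on $k$ proves surjectivity.

Now (T1) gives (a), and it excludes critical zeros of $\phi_j$. For (c), having $N$ critical zeros imposes $3N$ conditions on $2N+n$ parameters. For (d), an arc meets $N$ distinct parallel lines on which one coordinate is a rational constant. Common zeros on these lines impose $2N$ conditions on $N+2n$ parameters. In both cases we take $N$ large.

Finally, if $\int W\phi_j^2=0$, then
$$\dot A_j(\xi)=-(8\pi\kappa_j)^{-1/2}\int W\phi_j\psi,\qquad\psi=e^{\kappa_j\xi\cdot x}-R_{\be_j}(Ve^{\kappa_j\xi\cdot x}).$$
Since $\psi\notin L^2$, it is not a multiple of $\phi_j$. So $\dot A_j(\xi)\ne0$ for some such $W$, and (T1) completes (b).
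\end{proof}

Condition (G1) is open in $\cV$ by Lemma \ref{far}. We shrink $\cO$ around a potential satisfying (a) and (b). Then, throughout $\cO$, condition (G1) holds, the data $K,\cN,\cM_0,\cA_j$ are fixed, the $R_m$ are defined, and the numbers $\sum c_k\kappa_k$ with $c\in\N^n$, $|c|\le p$, are distinct.

We test radiation against the real smooth solutions $e=\cE(\lambda)\chi$ of $(L-\lambda)e=0$, where $\chi\in C_0^\infty$ is real.

\begin{lemma}\label{sep}
Let $V\in\cS$ and $\lambda>0$. These solutions take arbitrary real values at any finite set of points, even if $\chi$ is required to vanish near the points.
\end{lemma}

\begin{proof}
Otherwise $R(\lambda+i0)\nu=R(\lambda-i0)\nu$ off the points, for a nonzero combination $\nu$ of point masses. This function is both outgoing and incoming, so its far field vanishes and it is square integrable. An $L^2$ solution of $(L-\lambda)\psi=0$ outside a disc vanishes near infinity, by Kato's theorem \cite{K1}. Unique continuation then gives $\nu=0$.
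\end{proof}

We first treat the singular sources.

\begin{lemma}\label{sing}
If $p$ is not an odd integer, then (G2) for $j\ge2$, (G3) and (G4) are generic.
\end{lemma}

\begin{proof}
Each source has the form $S=\Theta(\phi_1,\dots,\phi_n)$, where $\Theta$ is a homogeneous distribution of degree $p$ depending on at most $n$ parameters $r$. In (G3) we fix a set $I$ containing the support of $r'$, and work on the open set of potentials with $pb_k<1$ for $k\in I$. Put $\Theta_k=(\pd_k\Theta)(\phi)$. Then
\begin{equation}\label{Euler}
\sum_k\phi_k\Theta_k=pS,\qquad\sum_k\Theta_k\nabla\phi_k=\nabla S .
\end{equation}

Consider the functions $\Gamma_\chi(V,r)=\la S,\cE(\lambda_m)\chi\ra$. They are continuously differentiable as required in (T2). Indeed, $\cE(\lambda_m)\chi$ and its variation grow at most polynomially, with their derivatives, and $\phi_k,\dot\phi_k$ and their derivatives are $O(e^{-c|x|})$ for each $c<\kappa_k$. This settles (G4).

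In the other two cases put $\Omega=e^{-\kappa_j\la x\ra}$ and $q=\phi_j/\Omega$. Then $S$ is $h_a(q)$ or $\delta_0(q)$ times a factor $O(\Omega^{p-2})$, because $|\phi_k|\lesssim\Omega^{1-\min(b_k,1)}$. By \eqref{q}, the pullbacks by $q$ of $h_a,\delta_0$ and their derivatives cost only powers of $\la x\ra$ on unit discs. So the integral and its derivatives converge locally uniformly in $(V,r)$.

\emph{Step 1: a singularity gives surjectivity.} Suppose that $S$ does not radiate at $\lambda=\lambda_m$. Suppose also that, for some $\tau\in\R$ and some disc $U$,
\begin{equation}\label{hyp}
\begin{gathered}
S\in H^\tau_{loc}(U),\qquad\Theta_k\in H^{\tau-1}_{loc}(U),\\
S\notin H^{\tau+1}\text{ near each point of some arc }\Sigma\subset U.
\end{gathered}
\end{equation}
Put $w=R(\lambda+i0)S=R(\lambda-i0)S$ and $e=\cE(\lambda)\chi$. The resolvent identity gives
$$\dot\Gamma_\chi=-\la W,B_\chi\ra,\qquad B_\chi=ew+\sum_k\phi_k\psi_k+\sum_kc_k\phi_k^2 .$$
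The last sum comes from $\dot\lambda_m$, and $\psi_k$ is the distribution $\varphi\mapsto\la e\Theta_k,R_{\be_k}\varphi\ra$.

We have $(L-\lambda)w=S$, and $(L-E_k)\psi_k=e\Theta_k$ modulo a multiple of $\phi_k$. Hence $w\in H^{\tau+2}_{loc}(U)$ and $\psi_k\in H^{\tau+1}_{loc}(U)$. The first identity in \eqref{Euler} gives
$$\Delta B_\chi\equiv-(p+1)eS+2\sum_k\nabla\phi_k\cdot\nabla\psi_k\quad\text{modulo }H^{\tau+1}_{loc}(U).$$
Modulo $H^{\tau-1}_{loc}(U)$, the second gives
$$\Delta\sum_k\nabla\phi_k\cdot\nabla\psi_k\equiv-\operatorname{div}\Bigl(e\sum_k\Theta_k\nabla\phi_k\Bigr)\equiv-\Delta(eS).$$
Therefore
\begin{equation}\label{kink}
\Delta^2B_\chi\equiv-(p+3)\Delta(eS)\quad\text{modulo }H^{\tau-1}_{loc}(U).
\end{equation}
If $B_\chi=0$, then $eS\in H^{\tau+1}_{loc}(U)$, and so $e=0$ on $\Sigma$.

By Lemma \ref{sep} we can choose $\chi_1,\dots,\chi_{n+1}$ in a fixed countable dense set so that the corresponding $e$ are linearly independent on $\Sigma$. Then $(\Gamma_{\chi_1},\dots,\Gamma_{\chi_{n+1}})$ vanishes and has a surjective derivative. There are countably many choices of $j,a,I,m$ and the $\chi_i$. By (T2), for generic $V$ and all $r$, every source satisfying \eqref{hyp} radiates.

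\emph{Step 2: the sources are singular.} Let $V$ have the properties in Lemma \ref{eig}. For $j\ge2$ the function $\phi_j$ changes sign. By (b) and (d), it has a regular zero $x_0$ at which no other $\phi_k$ vanishes.

Since $p$ is not odd, $h_a$ belongs to $H^t$ near $0$ exactly when $t<p-|a|+1/2$. Thus $S_a$ satisfies \eqref{hyp} near $x_0$ with $\tau=p-|a|$. This proves (G2) for $j\ge2$.

For (G3), put $y'=r'\phi'(x_0)\ne0$. It suffices to find $m$ with $\lambda_m>0$, $|m'|>(p+2)K$ and $g_m(y')\ne0$, since \eqref{hyp} then holds with $\tau=-1$. Let $w\in\C$ and $b=\operatorname{Im}w$. Expanding the integrand for large $|y|$, we find that
$$\int_{-Y}^Yf(y+w)\,dy=G(b)+P_Y(w,\bar w)+o(1)\qquad(Y\to\infty),$$
locally uniformly in $w$. Here $P_Y$ is a polynomial of degree at most $p+1$, and
$$G(b)=\begin{cases}i\alpha\sqrt\pi\,\dfrac{\Gamma(-p/2)}{\Gamma((1-p)/2)}\,|b|^pb&\text{if }p\notin\N,\\[2ex]-2i\alpha\dbinom{(p-1)/2}{p/2}\,b^{p+1}\log|b|&\text{if $p$ is even.}\end{cases}$$
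In both cases the constant is nonzero. Thus, for $|m'|>p+2$, the number $g_m(y')$ is the $m'$th Fourier coefficient of the odd function $G(\sum_{k\ne j}y_k\sin\theta_k)$.

Suppose that no $m$ as required exists. Then the numbers $\sum_{k\ne j}m_k(E_k-E_j)=\lambda_m-E_j$ are bounded above on the Fourier support of this function. By oddness they are also bounded below. Bernstein's inequality, applied to the Fej\'er means, shows that
$$t\mapsto G\Bigl(\sum_{k\ne j}y_k\sin\bigl(\theta_k+t(E_k-E_j)\bigr)\Bigr)$$
is smooth for every $\theta'$. But for suitable $\theta_k\in\{0,\pi\}$, the argument of $G$ has a simple zero at $t=0$. This is a contradiction, and (G3) follows.

For (G4), let $I$ be the support of $r$. Choose $m\in\Z_1^n$ supported in $I$ with $\lambda_m>0$ and $|m|>p$. The Mellin transform of the Bessel function $J_1$ gives
$$\int_0^\infty J_1(t|w|)\frac w{|w|}\,\frac{dt}{t^{p+1}}=\frac{\Gamma((1-p)/2)}{2^{p+1}\Gamma((p+3)/2)}\,|w|^{p-1}w,$$
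where the Taylor terms of degree less than $p$ are subtracted from $J_1$. These terms are polynomials in $w,\bar w$. For $w=\sum y_ke^{i\theta_k}$ they have no $m$th harmonic. The addition formula for Bessel functions therefore yields, for $y$ supported in $I$,
\begin{equation}\label{Bessel}
f_m(y)=c\int_0^\infty\prod_{k\in I}J_{m_k}(ty_k)\,\frac{dt}{t^{p+1}},\qquad c\ne0 .
\end{equation}

Some combination $\varphi=\sum_{k\in I}\pm r_k\phi_k$ changes sign. If $1\notin I$, this follows from orthogonality to $\phi_1$. If $1\in I$, choose the sign of the first term so that $\la\varphi,\phi_1\ra>0$. Then choose the sign of the most slowly decaying term so that $\varphi<0$ at some distant point.

By (c) and (d), there is an arc of regular zeros of $\varphi$ on which no $\phi_k$ vanishes, and on which no signed combination other than $\pm\varphi$ vanishes. Near this arc, \eqref{Bessel} and the asymptotics of Bessel functions give
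$$S=\operatorname{Re}\int_1^\infty e^{it\varphi(x)}a(t,x)\,dt\quad\text{modulo }C^\infty,$$
where $a$ is an elliptic classical symbol of order $-p-1-|I|/2$. Each $\Theta_k$ has the same form with a symbol of order at most one higher. So $S$ is in $H^t$ near a point of the arc exactly when $t<p+(|I|+1)/2$, and \eqref{hyp} holds with $\tau=p+|I|/2$.
\end{proof}

It remains to treat the smooth sources.

\begin{lemma}\label{smooth}
If $p$ is not an odd integer, then (G2) for $j=1$ is generic. If $p$ is an odd integer, then (G0) is generic.
\end{lemma}

\begin{proof}
These are finitely many open conditions, one for each $a\in\cA_1$ or $m\in\cM_0$. So it suffices to achieve one of them by a small perturbation of a given $V\in\cO\cap C_0^\infty$.

\emph{Step 1: the deformation.} Fix distinct points $y_i$ and a nonzero function $0\le\beta\in C_0^\infty(B_0)$. For small $\delta>0$ and $0\le t\le1$, put
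$$h=1+t\delta^{-3/4}\sum_i\beta\Bigl(\frac{x-y_i}\delta\Bigr),\qquad V^t=E_1+\frac{\Delta(h\phi_1)}{h\phi_1}.$$
Then $V^t\in C_0^\infty$ is analytic in $t$, and $V^0=V$. A superscript $t$ marks objects belonging to $V^t$. The ground state representation gives
\begin{equation}\label{form}
\la(L^t-\lambda)hu,hv\ra=\int h^2\Bigl(\phi_1^2\,\nabla\frac u{\phi_1}\cdot\nabla\frac v{\phi_1}+(E_1-\lambda)uv\Bigr)dx .
\end{equation}
We have $\int(h^2-1)\lesssim\delta^{1/2}$ and $\int(h^2-1)|u|^2\lesssim\delta^{1/4}\|u\|_{H^1}^2$.

Apply the min-max principle, using $h\ge1$ for lower bounds and the functions $h\phi_k$ for upper bounds. It shows that $E^t_k=E_k+O(\delta^{1/4})$ for $k\le n$, and that the rest of the spectrum lies in $[-C\delta^{1/4},\infty)$.

Hence, for small fixed $\delta$, the objects $\phi_k^t$ and $R^t_m$ are analytic on $0\le t\le1$ in exponentially weighted spaces. For $\phi_k^t$ any rate below $\min_t\kappa_k^t$ is allowed. For $\lambda_m>0$, the function $e^t=\cE^t(\lambda^t_m)\chi$ is analytic in $t$ if we allow arbitrarily slow exponential growth in $x$, because $V^t$ has compact support. Finally, $\phi_1^t$ is a constant multiple of $h\phi_1$.

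It follows that $\la S^t_a,e^t\ra$ and $\la S^t_{m,c},e^t\ra$ are analytic in $t$. It is therefore enough to show that the relevant pairing or determinant is nonzero at $t=1$. It is then nonzero for all small $t>0$.

\emph{Step 2: concentration.} Let $t=1$ and $\delta\to0$. Put
$$\ell=\frac1{2\pi}\log\frac1\delta,\qquad M=\int_{|x-y_i|<\delta}h^{p+1}dx\gtrsim\delta^{-1}.$$
Let $\bar u_i$ be the mean of $u$ on the circle $|x-y_i|=\delta$. For $q<\infty$,
\begin{equation}\label{tr}
|\bar u_i|\lesssim\sqrt\ell\,\|u\|_{H^1},\qquad\|u(y_i+\delta\,\cdot)-\bar u_i\|_{L^q(B_0)}\lesssim\|\nabla u\|_{L^2}.
\end{equation}
Say that a family $hu$ has \emph{traces} $c_i$ if $u$ is bounded in $H^1$ and $u(y_i+\delta\,\cdot)\to c_i$ in $L^q(B_0)$ for all $q<\infty$.

For real $u$ let $\|u\|_*^2=\la(L^1-E_1+1)hu,hu\ra\gtrsim\|u\|^2_{H^1}$. By the spectral theorem,
\begin{equation}\label{res}
\|h^{-1}R^1_mg\|_*\lesssim\sup_{\|v\|_*\le1}|\la g,hv\ra|.
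\end{equation}
By \eqref{form}, $\la(L^1-E_k)h\phi_k,hv\ra=O(\delta^{1/4})\|v\|_*$. Hence $\|\phi_k^1/h-\phi_k\|_*\lesssim\delta^{1/4}$, and $\phi_k^1$ has traces $\phi_k(y_i)$.

Let $\chi$ vanish near the $y_i$ and put $e=\cE(\lambda_m)\chi$. Then $e^1$ has traces $e(y_i)$, with the $H^1$ bound replaced by bounds in $H^1_{loc}$ and in $L^\infty$ near infinity. To see this, write
$$R^1(\lambda_m^1\pm i0)\chi=h\bigl(R(\lambda_m^1\pm i0)\chi+u\bigr).$$
By \eqref{form}, $hu$ is an outgoing or incoming solution with a source supported in the small discs, of size $O(\delta^{1/4})$ in the dual norm in \eqref{res}. So $\|u\|_{H^1_{loc}}$ is controlled by $\delta^{1/4}+\|u\|_{L^2(B)}$ for a large disc $B$.

If $\delta^{-1/4}\|u\|_{L^2(B)}$ were unbounded, normalization would give in the limit a nonzero outgoing or incoming $H^1_{loc}$ solution of $(L-\lambda_m)u=0$ off the $y_i$. Points are removable for $H^1$, so this contradicts Rellich's uniqueness theorem. Thus $u=O(\delta^{1/4})$ in $H^1_{loc}$, which proves the assertion.

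For (G2), take one point $y_1$ at which no $\phi_k$ vanishes, and choose $e$ with $e(y_1)=1$. The integral outside the small disc stays bounded, so
$$M^{-1}\la S^1_a,e^1\ra\to S_a(y_1)\ne0 .$$
This proves the first assertion of the lemma.

\emph{Step 3: odd powers.} Let $h^pg$ be a product of $p$ families with traces, and let $g_i$ be the product of their traces at $y_i$. We claim that
\begin{equation}\label{pt}
\la h^pg,\phi_k^1\ra=O(M),\qquad(M\ell)^{-1}R^1_m(h^pg)\text{ has traces }g_i .
\end{equation}
The first bound follows from the definition of traces. For the second, put $hu=R^1_m(h^pg)$. By \eqref{tr} and \eqref{res}, $\|u\|_{H^1}\lesssim M\sqrt\ell$. In \eqref{form} take
$$v=\frac{\phi_1}{2\pi}\min\Bigl(\log\frac{r_0}\delta,\ \log_+\frac{r_0}{|x-y_i|}\Bigr),$$
with $r_0$ small and fixed. The function $v/\phi_1$ is constant on each small disc, so the right side equals $\phi_1(y_i)\bar u_i+O(\|u\|_{H^1})$. The left side equals $M\ell\,\phi_1(y_i)(g_i+o(1))$, since the projection present when $m=\be_k$ contributes only $O(M)$. Now \eqref{pt} follows from \eqref{tr}.

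Expand the solution of \eqref{sys2} for $V^1$ in powers of $\mu$:
$$\Phi=\sum_{N\ge0}\mu^N\Phi_N,\qquad\omega-E^1=\sum_{N\ge1}\mu^N\omega_N.$$
We apply \eqref{pt} inductively, coefficient by coefficient in $r$ and $\theta$. It gives $\omega_N=O((M\ell)^N/\ell)$. By \eqref{tr} and \eqref{res}, the terms of \eqref{sys2} containing $\omega-E^1$ then contribute nothing to the traces. So $(M\ell)^{-N}\Phi_N$ has trace $\varphi_N$ at $y_i$, where $\varphi=\sum\mu^N\varphi_N$ is the formal solution of the scalar equation
$$\varphi=\sum_k\xi_k-\mu\,\Pi_{\cN}f(\varphi),\qquad\xi_k=r_ke^{i\theta_k}\phi_k(y_i).$$
Here $\Pi_\cN$ keeps the harmonics in $\cN$.

Each $(-\alpha)^N\varphi_N$ is a polynomial in $\xi,\bar\xi$ with nonnegative coefficients. For $m\in\cM_0$ and $N=N(m)$, we conclude that
\begin{equation}\label{lim}
\frac{\la S^1_{m,c},e^1\ra}{M(M\ell)^N}\to\alpha(-\alpha)^NC_{m,c}\sum_i\phi(y_i)^{[m]+2c}\,e(y_i),
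\end{equation}
where $C_{m,c}\ge0$ counts the ways of producing the monomial $\xi^{m_++c}\bar\xi^{m_-+c}$. Here $m_\pm$ are the positive and negative parts of $m$.

In fact $C_{m,c}>0$. Since $1+N(p-1)<|m|$, there are $m^0,\dots,m^N\in\Z_1^n$ with $|m^l|=1+l(p-1)$ and $m^l_\pm\le m^{l+1}_\pm\le m_\pm$. They belong to $\cN$ by the minimality of $m$. Multiplying successively by $(p-1)/2$ factors $\xi_k$ and as many factors $\bar\xi_k$, we pass through these harmonics and reach the required monomial.

The functions $\phi^{[m]+2c}$ have distinct exponential decay rates along a ray on which no $A_k$ vanishes, so they are linearly independent. Choose the points $y_i$ so that the matrix $(\phi(y_i)^{[m]+2c})_{i,c}$ is square and invertible. By Lemma \ref{sep}, choose solutions $e_l$ with $(e_l(y_i))$ the identity matrix. Then \eqref{lim} gives $\det\la S^1_{m,c},e^1_l\ra\ne0$ for small $\delta$. This proves the second assertion.
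\end{proof}

By Baire's theorem and Lemmas \ref{eig}, \ref{sing} and \ref{smooth}, the set $\cO$ contains a nonresonant $V_0$ satisfying (G0) if $p$ is an odd integer, and (G1)--(G4) otherwise. Together with Section 4, this proves Proposition \ref{key}, and the proof of Theorem \ref{main} is complete.

\end{document}
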